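\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Rp}{\mathfrak{R}^{+}}
\newcommand{\Ru}{\mathfrak{R}^{\mathrm{u}}}
\newcommand{\Ro}{\mathfrak{R}^{\ge1}}
\newcommand{\Rb}{\mathfrak{R}^{\mathrm{bg}}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\p}{\partial}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\spf}{\operatorname{sf}}
\newcommand{\loc}{\mathrm{loc}}

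\begin{document}

\title[Spaces of complete uniformly PSC metrics]{Spaces of complete metrics of uniformly positive scalar curvature on non-compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the weak homotopy type of the space of complete metrics of uniformly positive scalar curvature, with the $C^\infty_{\loc}$-topology, for two large classes of non-compact manifolds. On every orientable $3$-manifold this space is empty or weakly contractible. No bound on the geometry or the topology is assumed, and we do not divide by diffeomorphisms. In dimensions at least five the space is weakly contractible whenever the manifold has a single end which carries its fundamental group and its spherical second Stiefel--Whitney class. Index theory gives a converse. In particular, on a simply connected spin manifold of dimension at least six with simply connected ends, the complete metrics of scalar curvature at least one form a weakly contractible space exactly when there is one end.
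\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

Once a manifold is known to carry a metric of positive scalar curvature (PSC), one would like to understand the space of all such metrics. For closed manifolds the answer depends sharply on the dimension. In dimension three, Marques \cite{Mar} proved that the moduli space is connected, and Bamler--Kleiner \cite{BK} proved that the space itself is empty or contractible. In high dimensions the Dirac operator detects infinitely many path components \cite{Carr,BG} and non-trivial homotopy groups in infinitely many degrees \cite{BERW}. As far as we know, the homotopy type has not been determined for any closed PSC manifold of dimension at least four.

Much less is known for non-compact manifolds. The orientable $3$-manifolds with a complete metric of uniformly PSC are the possibly infinite connected sums of spherical space forms and copies of $S^2\times S^1$ \cite{BBM,Gromov,Wang}. Using Ricci flow, Bessi\`eres--Besson--Maillot--Marques \cite{BBMM} showed that those of these metrics which have bounded geometry form a connected space modulo diffeomorphisms. In high dimensions, Shi \cite{Shi} used relative eta invariants to find infinitely many components on certain connected sums, among the metrics which agree at infinity with a fixed metric of bounded geometry.

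In this paper we study the whole space of complete uniformly PSC metrics, with no condition at infinity. We determine its weak homotopy type for all orientable $3$-manifolds and for a large class of manifolds of higher dimension.

\subsection{Summary of the main results}

Let $M$ be a connected manifold without boundary, and write $\kappa_g$ for the scalar curvature of $g$. We consider the spaces of complete metrics
\[
\Rp(M)\supset\Ru(M)\supset\Ro(M)\supset\Rb(M)
\]
defined by $\kappa>0$, by $\inf\kappa>0$, by $\kappa\ge1$, and by $\kappa\ge1$ together with bounded sectional curvature and positive injectivity radius. All of them carry the $C^\infty_{\loc}$-topology, as in \cite{BBMM,Shi}. A weakly contractible space is understood to be non-empty.

\begin{theorem}[cf.\ Section~\ref{S:three}]\label{T:three}
Let $M$ be an orientable $3$-manifold. Then each of the spaces $\Ru(M)$, $\Ro(M)$ and $\Rb(M)$ is empty or weakly contractible.
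\end{theorem}

This extends the theorem of Bamler--Kleiner, on which the proof relies, to non-compact manifolds. The main theorem of \cite{BBMM} says that $\Rb(M)/\mathrm{Diff}(M)$ is path-connected. Theorem~\ref{T:three} removes the quotient, removes the bound on the geometry, and covers all homotopy groups.

In high dimensions, one might expect from the closed case that the space is always complicated. The opposite is often true.

\begin{theorem}[cf.\ Section~\ref{S:high}]\label{T:high}
Let $M$ be a non-compact $n$-manifold satisfying one of the following conditions.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item $n\ge3$, and $M$ has an exhaustion $\emptyset=W_0\subset W_1\subset\cdots$ in which each $W_{j+1}$ arises from $W_j$ by attaching a collar and finitely many handles of index at most $n-3$.
\item $n\ge5$, and every compact set lies in a compact codimension-zero submanifold whose complement $U$ has the following properties: $U$ is connected, $\pi_1(U)\to\pi_1(M)$ is an isomorphism, and the universal cover of $U$ is spin only if that of $M$ is.
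\end{enumerate}
Then $\Rp(M)$, $\Ru(M)$ and $\Ro(M)$ are weakly contractible.
\end{theorem}

Condition (a) holds for $\RR^n$ and for all vector bundles of rank at least three over closed manifolds. Condition (b) is an analogue of the hypothesis of Wall's $\pi$--$\pi$ theorem. It holds for the complement of a point in any closed simply connected spin manifold of dimension at least five, and for infinite connected sums of such manifolds along a ray. Non-emptiness follows from classical surgery constructions (for recent existence results see \cite{Chen,Das}); the point of the theorem is the vanishing of all homotopy groups.

Neither the single end nor the condition on $\pi_1$ can be omitted from (b).

\begin{theorem}[cf.\ Section~\ref{S:index}]\label{T:index}
Let $M$ be a spin $n$-manifold.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item Suppose that $n\ge6$, that $M$ has at least two ends, and that $g\in\Ro(M)$. Then $\pi_k(\Ro(M),g)$ has an element of infinite order for every $k\ge1$ with $n+k\equiv0$ mod $4$.
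\item Suppose that $n\ge7$, $n\equiv3$ mod $4$, and $M=N\#N'$, where $N$ is a closed PSC manifold with non-trivial finite fundamental group and $\Ro(N')\ne\emptyset$. Then $\Ro(M)$ has infinitely many path components.
\end{enumerate}
\end{theorem}

Part (ii) shows that the metrics constructed in \cite[\S5.4]{Shi} remain in different components when the geometry at infinity is set free. Together, the last two theorems give the following characterization.

\begin{corollary}\label{C:iff}
Let $M$ be a simply connected spin manifold of dimension at least six, exhausted by compact codimension-zero submanifolds whose complementary components are simply connected. Then $\Ro(M)$ is weakly contractible if and only if $M$ has exactly one end.
\end{corollary}

Theorems~\ref{T:three} and~\ref{T:high} have a common mechanism. We deform a compact family of metrics until it is constant on a large compact set bounded by cylindrical necks. Then we repeat this outside the necks, so that all dependence on the parameter is pushed to infinity. In dimension three, the main step is to create necks along Gromov's $\mu$-bubbles by a deformation which works in families and needs no control of the geometry. The inequality behind this step, \eqref{E:Robin} below, is a version of one found by Wang--Zhu \cite{WZ}, who used it to construct uniformly PSC metrics. For related deformations on compact manifolds, see \cite{AB,BH,AFH,Yam}. In high dimensions we use the surgery method of Gromov--Lawson \cite{GL}, Gajer \cite{Gajer} and Chernysh \cite{Chernysh,EF}. The corresponding step for compact cobordisms is the existence of stable metrics, due to Ebert--Randal-Williams \cite{ERW}.

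We do not determine $\Rp(M)$ for all $3$-manifolds, and we do not know whether the weakly contractible spaces above are contractible.

\subsection{Organization of the paper}

Section~\ref{S:criterion} reduces weak contractibility to a statement about compact sets. We verify that statement in dimension three in Section~\ref{S:three}, and in high dimensions in Section~\ref{S:high}. Section~\ref{S:index} contains the proofs of Theorem~\ref{T:index} and Corollary~\ref{C:iff}.

\section{Necks and a criterion for weak contractibility}\label{S:criterion}

In this section we fix the terminology and describe how to push a family of metrics to infinity.

\subsection{Families and necks}\label{SS:necks}

Throughout, $V$ is a manifold whose boundary is compact, possibly empty, and has a collar with coordinate $t$. We let $h$ be a PSC metric on $\p V$.

\begin{definition}\label{D:family}
(1) A \emph{family on $(V,h)$} is a $C^\infty_{\loc}$-continuous assignment $x\mapsto g_x$ of complete PSC metrics, with $x$ in a compact polyhedron $X$, such that all $g_x$ equal $h+dt^2$ on one neighbourhood of $\p V$. A \emph{deformation} of it is a family $g_{x,s}$ over $X\times[0,1]$ with $g_{x,0}=g_x$.

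(2) A deformation is \emph{controlled} if there is $\epsilon>0$ such that
\[
\inf\kappa_{g_{x,s}}\ge\epsilon\min\{1,\inf\kappa_{g_x}\}\quad\text{for all }x,s.
\]
Compactly supported deformations are controlled.

(3) A \emph{domain} is a compact codimension-zero submanifold $C\subset V$ containing a neighbourhood of $\p V$. We put $\p_+C=\p C\setminus\p V$ and $V_C=\overline{V\setminus C}$.

(4) A metric has a \emph{neck} along a closed hypersurface if it has the form $h'+dt^2$ on a tubular neighbourhood. A family is \emph{frozen on $C$} if it is independent of $x$ near $C$ and has a neck along $\p_+C$.
\end{definition}

For a metric $g=h_t+dt^2$, put $A=\frac12\p_th_t$ and $H=\operatorname{tr}A$. Then
\begin{equation}\label{E:Fermi}
\kappa_g=\kappa_{h_t}-2\p_tH-H^2-|A|^2.
\end{equation}
We use two standard operations. First, a neck or collar can be \emph{lengthened} by deforming $dt^2$ to $\phi(t)^2dt^2$. This does not change the curvature.

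Second, let $h_s$ be a smooth path of PSC metrics on $\p V$, and let $\beta:[0,1]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $1$. By \eqref{E:Fermi}, the scalar curvature of $h_{s\beta(t/\Lambda)}+dt^2$ on $\p V\times[0,\Lambda]$ differs from that of its slices by $O(\Lambda^{-2})$. Suppose now that $g_{x,s}$ is a deformation, except that its boundary metric $h_s$ varies with $s$. We lengthen the collar and then use these cylinders to connect $h_0$ to $h_s$. For large $\Lambda$ this gives a true deformation. We call this \emph{inserting the path $h_s$}.

\subsection{The criterion}

\begin{proposition}\label{P:criterion}
Let $\cV$ be a class of pairs $(V,h)$ which contains $(M,\emptyset)$ and is closed under rescaling $h$. Assume the following.
\begin{enumerate}[label=\textup{(F)},leftmargin=*]
\item Let $(V,h)\in\cV$ and let $K\subset V$ be compact. Every family of uniformly PSC metrics on $(V,h)$ over a sphere has a controlled deformation to a family frozen on a domain $C\supset K$, such that $V_C$ with its boundary metric lies in $\cV$.
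\end{enumerate}
Then $\Ru(M)$ and $\Ro(M)$ are empty or weakly contractible. If \textup{(F)} holds for all families over spheres, the same is true of $\Rp(M)$.
\end{proposition}

\begin{proof}
Take a map from $S^k$, $k\ge0$, to one of these spaces. We construct a homotopy in that space over the time interval $[0,\infty)$, and an exhaustion $\emptyset=W_0\subset W_1\subset\cdots$ of $M$ by domains. At time $j$ the family will be frozen on $W_j$, with $\kappa\ge1$ on $W_j$, with $\kappa\ge2$ along $\p W_j$, and with exterior $(M_{W_j},h)\in\cV$. After time $j$ it will not change on $W_j$.

Let $g_x$ be the family on $V=M_{W_j}$ at time $j$. Apply (F), with $K$ as large as we like, to obtain $g_{x,s}$ and $C$. Choose $\mu\in(0,1]$ such that $\mu^2g_{x,1}$ has $\kappa\ge2$ on $C$. In the case of $\Ro(M)$, we also require that all $\mu^2g_{x,s}$ have $\kappa\ge1$ on $V$; this is possible because the deformation is controlled.

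First rescale $g_x$ gradually to $\mu^2g_x$ on $V$, inserting the path from $h$ to $\mu^2h$ in a cylinder of length at least $1$. Since $\kappa_h\ge2$, we can keep $\kappa\ge1$ on this cylinder. Then follow $\mu^2g_{x,s}$. Put $W_{j+1}=W_j\cup C$. This completes the induction step.

On each compact set the homotopy is eventually equal to a single metric $g_\infty$ with $\kappa\ge1$. A divergent curve crosses infinitely many of the inserted cylinders, so $g_\infty$ is complete. Thus the homotopy extends continuously to time $\infty$, where it is constant.
\end{proof}

\section{Uniformly PSC metrics on \texorpdfstring{$3$}{3}-manifolds}\label{S:three}

In this section we prove Theorem~\ref{T:three}. We first deform within a larger class of structures, in which necks can be created by compactly supported changes. We return to PSC metrics at the end by a conformal change.

\subsection{Positive pairs}

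For a metric $g$ and a vector field $Z$, put
\[
\cS(g,Z)=\kappa_g+2\dv_gZ-|Z|_g^2,\qquad L_g=-4\Delta_g+\kappa_g.
\]
The first expression is familiar from the Jang equation \cite{SY}, and for gradient fields it is Perelman's weighted scalar curvature. We call $(g,Z)$ a \emph{positive pair} if $\cS(g,Z)>0$. Families of positive pairs are defined as in Definition~\ref{D:family}, with all fields $Z_x$ supported in one compact subset of the interior. A neck of a pair is required to have $Z=0$.

We need four elementary facts. For a function $0\le\lambda\le1$,
\begin{equation}\label{E:concave}
\cS\big(g,(1-\lambda)Z_0+\lambda Z_1\big)\ge(1-\lambda)\cS(g,Z_0)+\lambda\cS(g,Z_1)+2\,d\lambda(Z_1-Z_0).
\end{equation}
In particular, the positive fields for a given metric form a convex set. For $\phi$ with compact support in the interior, integration by parts gives
\begin{equation}\label{E:form}
\int4|d\phi|^2+\kappa_g\phi^2\ge\int\cS(g,Z)\phi^2.
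\end{equation}
Next let $v>0$ be a function on an $m$-manifold, $m\ge2$. For $0\le s\le1$ put $g_s=v^{4s/(m-1)}g$ and $Z_s=-2(1-s)\nabla^{g_s}\log v$. Then $\cS(g,Z_0)=L_gv/v$, and the formulas for a conformal change give
\begin{equation}\label{E:conformal}
v^{4s/(m-1)}\cS(g_s,Z_s)=\frac{L_gv}{v}+\frac{s(2-s)}{m-1}\,|Z_0|_g^2\ge\frac{L_gv}{v}.
\end{equation}
Finally, let $g=h_t+dt^2$, and write $Z=Y_t+(H+\zeta)\p_t$ with $Y_t$ tangent to the slices. Since $\dv Z=\dv_{h_t}Y_t+\p_t(H+\zeta)+H(H+\zeta)$, formula \eqref{E:Fermi} yields
\begin{equation}\label{E:slice}
\cS(g,Z)=\cS(h_t,Y_t)-|A|^2+2\p_t\zeta-\zeta^2.
\end{equation}
The second $t$-derivatives of the metric have cancelled.

\begin{lemma}\label{L:factor}
Let $(g_x,Z_x)$ be a family of positive pairs on $(V,h)$, and suppose that $\cS_x=\cS(g_x,Z_x)$ has positive infimum for each $x$. After lengthening the collar, there is a continuous family of smooth functions $u_x$ such that
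\[
1\le u_x\le\mathrm{const},\qquad u_x=1\text{ near }\p V,\qquad L_{g_x}u_x\ge\tfrac12\cS_x.
\]
\end{lemma}

\begin{proof}
Attach the cylinder $\p V\times(-\infty,0]$ to $V$. Choose a function $\beta\ge0$, compactly supported in the interior of $V$, with $\kappa_{g_x}+\beta\ge\cS_x$ for all $x$. By \eqref{E:form}, on each member of a smooth compact exhaustion we can solve $L_{g_x}w=\beta$ with zero boundary values, and $w\ge0$.

These solutions satisfy $\int\cS_xw^2\le\int\beta w$. On any compact set, $\cS_x$ has a positive lower bound independent of $x$. Hence $\int\cS_xw^2\le\mathrm{const}$, and elliptic estimates bound $w$ in $C^\infty_{\loc}$ uniformly in $x$. Off the supports of $\beta$ and $Z_x$ the function $w$ is subharmonic, so it is uniformly bounded everywhere. On the cylinder, where $\kappa_h\ge c>0$, the maximum principle gives $w\le\mathrm{const}\cdot e^{\sqrt c\,t/2}$. A limit $w_x$ over the exhaustion is a global solution satisfying the same bounds.

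There is only one solution with $\int\cS_xw^2<\infty$. Indeed, the difference $e$ of two such solutions is in $L^2$. For a cut-off function $\chi$, \eqref{E:form} gives $\int\cS_x\chi^2e^2\le4\int|d\chi|^2e^2$, and completeness forces $e=0$. If $x_i\to x$, then every subsequential limit of $w_{x_i}$ is such a solution, by Fatou's lemma. So $w_x$ is continuous in $x$.

We have $L_{g_x}(1+w_x)\ge\cS_x$, and $w_x$ and its gradient decay uniformly along the cylinder. Cutting off $w_x$ far down the cylinder and adding $1$ gives $u_x$.
\end{proof}

\subsection{Creating a neck along a \texorpdfstring{$\mu$}{mu}-bubble}

For the rest of this section $V$ is an orientable $3$-manifold. A neck is \emph{round} if its cross-section is a union of round spheres.

\begin{lemma}\label{L:neck}
Let $K\subset\operatorname{int}K'$ be domains in $V$, and let $g$ be a metric on $B=\overline{K'\setminus K}$. Suppose that for some $\mu>0$ we have $\kappa_g>\mu^2$ and $\operatorname{dist}(\p_+K,\p_+K')>2\pi/\mu$. Then there are a domain $E$ with $K\subset\operatorname{int}E$ and $E\subset\operatorname{int}K'$, and a path of positive pairs on $B$, stationary near $\p B$, from $(g,0)$ to a pair with a round neck along $\p_+E$.
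\end{lemma}

\begin{proof}
\emph{Step 1: the hypersurface.} Choose a smooth function $\rho$ on $B$ with $|d\rho|\le1$, with $\rho<-\pi/\mu$ on $\p_+K$ and $\rho>\pi/\mu$ on $\p_+K'$, and with $\pm\pi/\mu$ as regular values. Let $B'$ be the union of those components of $\{|\rho|\le\pi/\mu\}$ which meet both levels $\pm\pi/\mu$. The function $f=-\mu\tan(\mu\rho/2)$ on the interior of $B'$ satisfies
\begin{equation}\label{E:f}
2|df|\le\mu^2+f^2.
\end{equation}
Put $\Omega_0=B'\cap\{\rho<0\}$. Consider the sets $\Omega$ of finite perimeter which agree with $\Omega_0$ near $\p B'$, and the functional
\[
\operatorname{area}(\p\Omega\setminus\p B')-\int(1_\Omega-1_{\Omega_0})f.
\]
It has a smooth minimizer $\Omega$; see \cite[\S5.1]{Gromov} and \cite[Proposition~2.1]{Zhu}. Let $\Sigma=\p\Omega\setminus\p B'$, with unit normal $\nu$ pointing out of $\Omega$. Then $\Sigma=\p_+E$, where $E$ is the union of $K$, $\{\rho\le-\pi/\mu\}$, $\overline\Omega$, and the components of $\{|\rho|\le\pi/\mu\}$ missing the level $\pi/\mu$.

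The first variation gives $H=f$ on $\Sigma$. The second variation and the Gauss equation give
\[
\int_\Sigma2|d\phi|^2+\kappa_\Sigma\phi^2\ge\int_\Sigma(\kappa_g+f^2-2|df|)\phi^2\ge\int_\Sigma(\kappa_g-\mu^2)\phi^2.
\]
Thus $\Sigma$ is a union of spheres. For the induced metric $h_0$, first eigenfunctions on the components give $v_0>0$ with $L_{h_0}v_0>0$. Put $Y=-2\nabla\log v_0$, so that $\cS(h_0,Y)>0$.

\emph{Step 2: the two sides.} Let $O=\overline{B'\setminus\Omega}$. We claim that
\begin{equation}\label{E:Robin}
2\int_\Sigma H\phi^2\le\int_O4|d\phi|^2+\mu^2\phi^2,\qquad
-2\int_\Sigma H\phi^2\le\int_\Omega4|d\phi|^2+\mu^2\phi^2
\end{equation}
for all smooth $\phi$ on $O$ and on $\overline\Omega$, respectively. The function $\psi=\max\{f,0\}\phi^2$ on $O$ is Lipschitz and vanishes near $\p B'$. Comparing $\Omega$ with $\Omega\cup\{\psi>\tau\}$ gives, for almost every $\tau>0$,
\[
\operatorname{area}(\Sigma\cap\{\psi>\tau\})\le\operatorname{area}(\{\psi=\tau\})-\int_{\{\psi>\tau\}}f.
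\]
We integrate in $\tau$ and use the coarea formula:
\[
2\int_\Sigma H\phi^2\le2\int_O|d\psi|-f\psi
\le\int_{O\cap\{f>0\}}2|df|\phi^2+4f|\phi||d\phi|-2f^2\phi^2.
\]
The first inequality of \eqref{E:Robin} now follows from $4f|\phi||d\phi|\le4|d\phi|^2+f^2\phi^2$ and \eqref{E:f}. For the second, remove the superlevel sets of $\max\{-f,0\}\phi^2$ from $\Omega$ instead.

Consider $L_g$ on the components of $\overline\Omega$ and of $O$, with the boundary condition $2\p_\nu v+Hv=0$ on $\Sigma$ and the Neumann condition on $\p B'$. By \eqref{E:Robin} and $\kappa_g>\mu^2$, its first eigenvalues are positive. Let $v>0$ be the first eigenfunctions. On each side of $\Sigma$, the field $-2\nabla\log v$ is then positive. Its $\nu$-component along $\Sigma$ is $H$, and it is tangent to $\p B'$.

\emph{Step 3: gluing the fields.} Suppose that two fields are positive on one side of a closed hypersurface and have the same normal component along it. Then we can interpolate between them, within positive fields, in an arbitrarily thin collar. To see this, let $t$ be the distance to the hypersurface. Take $\lambda(t)$ equal to $1$ near $0$, supported in the collar, and with $|t\lambda'|$ as small as we wish. The last term in \eqref{E:concave} is $O(|t\lambda'|)$, which proves the assertion.

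Write $g=h_t+dt^2$ near $\Sigma$, with $\p_t=\nu$, and fix a constant $a>2\max_\Sigma|A|^2$. By \eqref{E:slice}, the field $Y+(H+at)\p_t$ is positive near $\Sigma$. We interpolate the fields of Step~2 with this field near $\Sigma$, and with $0$ near $\p B'$. The result is a smooth positive field $Z$ supported in the interior of $B'$. Our path begins with $(g,sZ)$, $0\le s\le1$.

\emph{Step 4: the neck.} For small $\eta>0$, choose a smooth function $\psi$ with $0\le\psi'\le2$, $\psi=0$ near $0$, and $\psi(t)=t$ for $|t|\ge\eta$. Put $\psi_s=(1-s)t+s\psi$. On $|t|\le\eta$ we use the pairs
\[
g_s=h_{\psi_s(t)}+dt^2,\qquad Z_s=Y+(H_s+at)\p_t,
\]
where $H_s$ is the mean curvature of the slices in $g_s$. By \eqref{E:slice},
\[
\cS(g_s,Z_s)=\cS(h_{\psi_s},Y)-(\psi_s')^2|A|^2+2a-a^2t^2,
\]
with $A$ evaluated on the slice $\psi_s(t)$ of $g$. This is positive if $\eta$ is small. At $s=1$ the pair is $(h_0+dt^2,Y+at\p_t)$ near $\Sigma$. By the interpolation of Step~3 and convexity, we deform it to equal $(h_0+dt^2,Y)$ near $\Sigma$.

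By \eqref{E:conformal}, $(h_0,Y)$ is joined through positive pairs to $(v_0^4h_0,0)$. By uniformization, $v_0^4h_0$ is conformal to a round metric. Interpolating the logarithm of the conformal factor linearly keeps the Gauss curvature positive. So there is a smooth path $(\bar h_s,Y_s)$ of positive pairs on $\Sigma$ from $(h_0,Y)$ to a round metric with zero field.

Lengthen the product region to $\Sigma\times[-\Lambda,\Lambda]$, and let $0\le\beta\le1$ be a bump function in $(-1,1)$ equal to $1$ near $0$. For large $\Lambda$, the pairs $(\bar h_{s\beta(t/\Lambda)}+dt^2,Y_{s\beta(t/\Lambda)})$ are positive by \eqref{E:Fermi}. They complete the path.
\end{proof}

\subsection{Compact pieces}

We use three known results about a closed connected orientable $3$-manifold.
\begin{itemize}[leftmargin=*]
\item Its space of PSC metrics is empty or contractible \cite[Theorem~1.1]{BK}.
\item Given finitely many disjoint balls, the PSC metrics which equal prescribed torpedo metrics on them form a weakly equivalent subspace \cite{Chernysh,EF}. A torpedo is the standard rotationally symmetric PSC metric on a ball with a round cylindrical collar, of any radius.
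\item It has a PSC metric if and only if it is a connected sum of spherical space forms and copies of $S^2\times S^1$ \cite{Perelman,GL}. By uniqueness of the prime decomposition, this property passes to connected summands.
\end{itemize}

\begin{lemma}\label{L:compact}
Let $E$ be a compact orientable $3$-manifold whose boundary $(\p E,h)$ consists of round spheres. Suppose that $(E,h)$ carries a positive pair.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item Every family of positive pairs on $(E,h)$ over a sphere extends over the disc.
\item Every compact codimension-zero submanifold of $E$ bounded by spheres carries a PSC metric with any prescribed round product structure near its boundary.
\end{enumerate}
\end{lemma}

\begin{proof}
Given a family $(g_x,Z_x)$, lengthen the collar and take $u_x$ from Lemma~\ref{L:factor}. Move $Z_x$ linearly to $-2\nabla\log u_x$, and then follow \eqref{E:conformal} to $(u_x^2g_x,0)$. So every family can be deformed to a family of PSC metrics on $(E,h)$. Cap off the boundary spheres with torpedoes, obtaining a closed PSC manifold $\hat E$. The first two results above give (i).

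If we cap off a submanifold as in (ii), each component of the result is a connected summand of a component of $\hat E$. So (ii) follows from the third and second results.
\end{proof}

\subsection{Freezing a family}

\begin{proposition}\label{P:freeze}
Let $(\p V,h)$ consist of round spheres, and let $g_x$, $x\in X=S^k$, be a family of uniformly PSC metrics on $(V,h)$. Let $C$ be a domain bounded by spheres. Let $g_C$ be a PSC metric on $C$ which is $h+dt^2$ near $\p V$ and a round product near $\p_+C$. Then the family has a controlled deformation to one which is frozen on $C$ and equals $g_C$ there, up to lengthening the collar of $\p V$.
\end{proposition}

\begin{proof}
\emph{Step 1: necks that exist locally in the parameter.} Let $K$ be a domain. For each $x$, completeness and uniform positivity provide $K'$ and $\mu$ such that Lemma~\ref{L:neck} applies to $g_x$. This condition is open in $x$, so finitely many choices suffice for all of $X$. Repeating this, we find domains
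\[
C\subset K_0\subset K_0'\subset K_1\subset K_1'\subset\dots\subset K_k\subset K_k',
\]
each in the interior of the next, such that the conclusion of Lemma~\ref{L:neck} holds on $B_i=\overline{K_i'\setminus K_i}$ for every $g_x$ and every $i$. Choose cut-off functions $\chi_i$ equal to $1$ on $B_i$, whose supports are compact, pairwise disjoint, and disjoint from $C$.

Take a fine triangulation of $X$. For the barycentre $a$ of a simplex, let $i(a)$ be the dimension of that simplex, and let $U_a$ be the open star of $a$ in the barycentric subdivision. If $a\ne b$ and $i(a)=i(b)$, then $U_a\cap U_b=\emptyset$. Choose continuous functions $\theta_a:X\to[0,1]$ supported in $U_a$ such that the interiors of the sets $\{\theta_a=1\}$ cover $X$. If the triangulation is fine enough, then
\[
g_x+s\sum_a\min\{2\theta_a(x),1\}\,\chi_{i(a)}(g_a-g_x),\qquad0\le s\le1,
\]
is a PSC deformation. At its end, the metric on $B_{i(a)}$ is $g_a$ whenever $\theta_a(x)\ge\frac12$.

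Let $E_a$ be the domain which Lemma~\ref{L:neck} gives for $g_a$ on $B_{i(a)}$. Where $\theta_a(x)\ge\frac12$, we run the corresponding path of pairs up to time $2\theta_a(x)-1$. We obtain a family of positive pairs which has a fixed round neck along $\p_+E_a$ whenever $\theta_a(x)=1$.

\emph{Step 2: a common neck.} Triangulate $X$ again, so that each simplex $\tau$ lies in some set $\{\theta_a=1\}$. Among these $a$ take the unique one with $i(a)$ smallest, and put $E(\tau)=E_a$. If $\tau'$ is a face of $\tau$, then either $E(\tau')=E(\tau)$ or $E(\tau')\subset\operatorname{int}E(\tau)$.

Extend $g_C$ as a product slightly beyond $\p_+C$. By induction over the skeleta, we construct a deformation of pairs which ends in pairs equal to $(g_C,0)$ near $C$. Over $\tau$ it will be supported in the interior of $E(\tau)$.

Suppose that it is given over $\p\tau$. Over $\tau\times\{0\}\cup\p\tau\times[0,1]$ we then have a family of positive pairs on $E(\tau)$ with fixed round collars. Apply Lemma~\ref{L:compact}(i) to $\overline{E(\tau)\setminus C}$, or Lemma~\ref{L:compact}(ii) if $\tau$ is a vertex. This extends the family over $\tau\times\{1\}$ by pairs equal to $(g_C,0)$ near $C$. Now Lemma~\ref{L:compact}(i), applied to $E(\tau)$, extends it over $\tau\times[0,1]$. Outside $E(\tau)$ we keep the deformation stationary. This completes the induction.

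\emph{Step 3: return to metrics.} Steps 1 and 2 give a compactly supported deformation of positive pairs $(g_{x,s},Z_{x,s})$ starting at $(g_x,0)$. Apply Lemma~\ref{L:factor} to the final family on $V_C$, and append the required lengthening to the deformation. We obtain functions $u_x'$, which we extend by $1$ over $C$. Next apply Lemma~\ref{L:factor} to the whole deformation on $V$. After lengthening the collar of $\p V$ we obtain functions $u_{x,s}$. Concatenate the paths
\[
\big(1-s+su_{x,0}\big)^2g_{x,0},\qquad u_{x,s}^2\,g_{x,s},\qquad\big((1-s)u_{x,1}+su_x'\big)^2g_{x,1}.
\]
Each of these metrics has the form $u^2g$, where $1\le u\le\mathrm{const}$ and $L_gu\ge\frac12\cS$. It is therefore complete, and by \eqref{E:conformal} its scalar curvature is at least $\frac12u^{-3}\cS$. So this is a controlled deformation, and its end has the required form.
\end{proof}

\subsection{Proof of Theorem~\ref{T:three}}

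Let $\cV$ consist of all orientable $3$-manifolds with compact boundary made of round spheres. Suppose we are given a family and a compact set $K$ as in (F). Lemma~\ref{L:neck}, applied to one member of the family, and Lemma~\ref{L:compact}(ii) provide a domain $C\supset K$ and a metric $g_C$ as in Proposition~\ref{P:freeze}. Thus (F) holds, and Proposition~\ref{P:criterion} proves the theorem for $\Ru(M)$ and $\Ro(M)$.

For $\Rb(M)$ we make two modifications to the same homotopy. The first ensures that the limit has bounded geometry. If $\Rb(M)\ne\emptyset$, then $M$ is a connected sum, along a locally finite graph, of copies of finitely many spherical space forms \cite[Theorem~A.1]{BBMM}. Adding copies of $S^3$, we may assume that all vertices have degree at most three. We glue copies of finitely many PSC pieces with round collars and rescale. This gives $g_*\in\Rb(M)$ with $\kappa\ge2$ and with round necks along the boundaries of an exhaustion $W_j$.

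At stage $j$ of the proof of Proposition~\ref{P:criterion}, we take $C=\overline{W_{j+1}\setminus W_j}$ and $g_C=g_*|_C$. At the end of the stage we undo the rescaling and the lengthening on $C$, inserting the resulting path of boundary metrics in the collar of $M_{W_{j+1}}$. This keeps $\kappa\ge1$, and the limit becomes $g_*$.

The second modification ensures bounded geometry at finite times. Apart from compactly supported changes and constant rescalings, we have used only the conformal factors of Lemma~\ref{L:factor}. In the present case $\cS_x\ge c>0$ for all $x$. In the proof of that lemma, replace the potential $\kappa_{g_x}$ by $\chi\kappa_{g_x}+(1-\chi)c$, where $\chi$ is a cut-off function equal to $1$ on the attached cylinder and on a large compact set. The same proof gives $u_x=1+w_x$ with $L_{g_x}u_x\ge c/2$, which suffices for Step~3 above. Now $4\Delta w_x=cw_x$ outside a compact set. If $g_x$ has bounded geometry, Schauder estimates in harmonic coordinates bound $dw_x$ and $\nabla^2w_x$. Hence $u_x^2g_x$ has bounded curvature. Its unit balls have volume bounded below, so its injectivity radius is positive. The same applies to convex combinations of such factors. \qed

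\section{Complete PSC metrics in high dimensions}\label{S:high}

In this section we prove Theorem~\ref{T:high}. All deformations will be compactly supported deformations of PSC metrics.

\subsection{A local Gromov--Lawson deformation}

The following lemma is a form of the parametrized Gromov--Lawson construction \cite{GL,Chernysh,EF}. We include a proof because we need its locality and the explicit formula \eqref{E:GL}.

Let $q\ge3$, $\alpha=(q-2)/2$, and $r=|z|$ for $z\in\RR^q$. Write the torpedo metric of radius $1$ as $G=\hat r^{-2}|dz|^2$, where $\hat r>0$ is smooth and radial, and $\hat r=r$ for $r\ge1$. Put $\hat r_\tau(z)=\tau\hat r(z/\tau)$. Then $G_\tau=\hat r_\tau^{-2}|dz|^2$ is isometric to $G$ and is cylindrical on $r\ge\tau$. We have $r=O(\hat r_\tau)$ and $|\nabla^j\hat r_\tau|=O(\hat r_\tau^{1-j})$. Since $\kappa_G$ has a positive lower bound,
\begin{equation}\label{E:super}
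-\Delta\hat r_\tau^{-\alpha}\ge c_0\,\hat r_\tau^{-\alpha-2}\qquad\text{for some }c_0>0.
\end{equation}

\begin{lemma}\label{L:GL}
Let $(P,\gamma)$ be a compact Riemannian manifold, possibly with boundary. Let $g_x$ be a compact family of PSC metrics on $P\times D^q$ such that
\begin{equation}\label{E:adapted}
g_x=\gamma_x+|dz|^2\quad\text{along }P\times\{0\},
\end{equation}
where $\gamma_x$ is the induced metric on $P$. Choose $\Lambda$ sufficiently large, $\rho$ sufficiently small, then $\delta$ sufficiently small, and finally any $0<\tau\le\delta e^{-4\Lambda}$. Then there is a deformation
\begin{equation}\label{E:GL}
g_{x,s}=(1-a_s)g_x+a_s\gamma+b_s|dz|^2,
\end{equation}
supported in $r\le\rho$, with scalar curvature at least $\frac12\min\kappa_{g_x}$, such that $g_{x,1}=\gamma+\delta^2G_\tau$ on $r\le\delta e^{-2\Lambda}$. Here $a_s$ and $b_s$ are radial functions which depend only, and continuously, on $s,\Lambda,\rho,\delta,\tau$.
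\end{lemma}

\begin{proof}
The deformation has two parts. Fix a cut-off function $\chi$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. The first part is
\[
g_x+F-|dz|^2,\qquad F=u^{2/\alpha}|dz|^2,\qquad u=1+s\chi(r/\rho)(\delta/\hat r_\tau)^\alpha.
\]
On $\rho/2\le r\le\rho$ it tends to $g_x$ in $C^2$ as $\delta\to0$. On $r\le\rho/2$ put $\theta=(u-1)/u$ and $\ell=u^{1/\alpha}\hat r_\tau=O(\rho)$. By \eqref{E:super}, $\kappa_F\ge c_1\theta\ell^{-2}$ with $c_1>0$. We claim that
\begin{equation}\label{E:error}
\kappa_{g_x+F-|dz|^2}=\kappa_{g_x}+\kappa_F+O(\theta/\ell),
\end{equation}
with a constant independent of all the parameters. For small $\rho$, it follows that the scalar curvature on $r\le\rho/2$ is at least $\kappa_{g_x}$.

Write $g_x=\gamma_x+|dz|^2+e$, where $e$ vanishes along $P$. At a point $(p_0,z_0)$ use the coordinates $(p-p_0)/\ell$ and $(z-z_0)/\hat r_\tau$, with $\ell$ and $\hat r_\tau$ evaluated at that point, and multiply all tensors by $\ell^{-2}$. Then $\gamma_x+F$ is uniformly positive definite and has bounded $2$-jet. Since $\hat r_\tau\le\ell$, the $2$-jet of $e$ is $O(\ell)$. Scalar curvature is a smooth function of the $2$-jet, so adding $e$ changes the unscaled scalar curvature by $O(1/\ell)$. This proves \eqref{E:error} where $\theta\ge\frac12$.

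Where $\theta\le\frac12$, the $2$-jet of $F-|dz|^2$ is $O(\theta)$. Consider the mixed second difference of scalar curvature at $\gamma_x+|dz|^2$ in the directions $e$ and $F-|dz|^2$. It is $O(\theta\ell)$ in the scaled units, and it equals $\ell^2(\kappa_{g_x+F-|dz|^2}-\kappa_{g_x}-\kappa_F)$. This proves \eqref{E:error} there too.

Let $g_x'$ be the end of the first part. The second part is
\[
(1-s\lambda)g_x'+s\lambda(\gamma+\delta^2G_\tau).
\]
Here $\lambda$ is radial, equals $0$ for $r\ge\delta e^{-\Lambda}$ and $1$ for $r\le\delta e^{-2\Lambda}$, and its first two derivatives in $\log r$ are $O(1/\Lambda)$. On $r\le\delta e^{-\Lambda}$ we have $F=\delta^2(1+(\hat r_\tau/\delta)^\alpha)^{2/\alpha}G_\tau$. So, in the coordinates above with $\delta$ in place of $\ell$, the $2$-jet of the new metric is within $O(\delta+e^{-\alpha\Lambda}+\Lambda^{-1})$ of that of the product of a flat metric with $G_\tau$. Its scalar curvature is therefore at least a positive multiple of $\delta^{-2}$. Both parts have the form \eqref{E:GL}.
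\end{proof}

Condition \eqref{E:adapted} can always be arranged by a preliminary deformation. There is a unique automorphism $\Phi_x$ of $TP\oplus\RR^q$ which is the identity on $TP$, maps $\RR^q$ isometrically onto the $g_x$-orthogonal complement of $TP$, and induces a positive symmetric map on the quotient $\RR^q$. Put $\Phi_{x,s}=1-s+s\Phi_x$. Multiply the vector field $(p,z)\mapsto(\p_s\Phi_{x,s})\Phi_{x,s}^{-1}(0,z)$ by a radial cut-off. Its flow fixes $P$ and has differential $\Phi_{x,s}$ there, and we pull back $g_x$ by this flow.

This step is trivial if \eqref{E:adapted} already holds. Like \eqref{E:GL}, it preserves a product structure near $\p P$, and it preserves independence of $x$ there. We include it whenever we apply Lemma~\ref{L:GL}.

\subsection{Handles and surgeries}

Let $n=\dim V$. Call a domain \emph{thin} if it is obtained from a collar of $\p V$ by attaching handles of index at most $n-3$.

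\begin{lemma}\label{L:handle}
If $C$ is thin, then every family on $(V,h)$ has a compactly supported deformation to a family frozen on $C$.
\end{lemma}

\begin{proof}
By induction we may assume that there is one handle, of index $p=n-q$ with $q\ge3$. Pulling back by an ambient isotopy is a deformation, so it suffices to freeze the family on a domain isotopic to $C$. For $p=0$ this is Lemma~\ref{L:GL} at a point.

Let $p\ge1$. Extend the core of the handle through the collar to a disc $P$ with $\p P\subset\p V$. Choose a tubular neighbourhood $P\times D^q$ which is a product in the collar, and a metric $\gamma$ on $P$ equal to $g_{S^{p-1}}+dt^2$ near $\p P$. Apply Lemma~\ref{L:GL}. Near $\p V$ the resulting metrics are $h_s+dt^2$, with $h_s$ independent of $x$. Inserting the path $h_s$, we obtain a deformation.

The final family is independent of $x$ on the inserted cylinder, on an adjacent collar where it is $h_1+dt^2$, and on a tube where it is $\gamma+\delta^2G_\tau$. Having fixed $\delta$, let $\ell$ be large. Take $\tau$ so small that the cylindrical part of the torpedo has length at least $\ell$, and lengthen the collar to length $\ell$. The collar and the tube then overlap in a region which contains
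\[
\big(S^{p-1}\times S^{q-1},\ g_{S^{p-1}}+\delta^2g_{S^{q-1}}\big)\times[0,\ell]^2.
\]
The flat square has coordinates $(t,\varrho)$, where $\varrho$ is arclength in the direction away from $P$.

Let $\Gamma$ be a curve in the square which follows $\{t=1\}$ near $\varrho=\ell$, follows $\{\varrho=1\}$ near $t=\ell$, and turns between these segments with curvature $\omega=O(1/\ell)$. Use $\Gamma$ to round the corner of the union of the collar $\{t\le1\}$ and the tube $\{\varrho\le1\}$. Together with the inserted cylinder, this gives a domain isotopic to $C$, near which the family is independent of $x$. There is a neck along its boundary, except where $\Gamma$ is curved.

In normal coordinates along $\Gamma$, the flat metric is $d\nu^2+(1+\nu\omega(\sigma))^2d\sigma^2$. Fix a function $\psi$ with $\psi=0$ near $0$ and $\psi(\nu)=\nu$ for $|\nu|\ge\frac12$, and put $\psi_s=(1-s)\nu+s\psi$. Deform the flat metric to $d\nu^2+(1+\psi_s\omega)^2d\sigma^2$. Nothing changes where $\omega=0$. The Gauss curvature is $-\psi_s''\omega/(1+\psi_s\omega)=O(1/\ell)$, which for large $\ell$ is dominated by the curvature of the factor $S^{q-1}$. At $s=1$ there is a neck along the whole boundary.
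\end{proof}

\begin{lemma}\label{L:surgery}
Let $n\ge5$. The conclusion of Lemma~\ref{L:handle} also holds for any domain $C$ which becomes thin after surgeries on finitely many disjoint framed $2$-spheres in its interior.
\end{lemma}

\begin{proof}
We describe one surgery; several are treated simultaneously. By Lemma~\ref{L:GL}, we may assume that $g_x=g_{S^2}+\delta_0^2G$ on the surgery tube $T=S^2\times D^{n-2}$, with $T$ ending in the cylindrical part of the torpedo. Put $\gamma=\delta_0^2g_{S^{n-3}}$. Replace $T$ by $T'=D^3\times S^{n-3}$ with the metric $G+\gamma$, where $G$ now denotes the $3$-dimensional torpedo. We obtain a family $g_x'$ on the surgered manifold. Lemma~\ref{L:handle} gives a deformation $g_{x,s}'$ to a family frozen on the surgered domain $C'$.

Apply Lemma~\ref{L:GL} to the whole family $(g_{x,s}')$, with $P=\{0\}\times S^{n-3}$ and the metric $\gamma$. We scale the coordinate $z$ on $D^3$ so that $G=|dz|^2$ at the origin. We also choose the parameters so that the lemma applies to the single metric $G$ on $D^3$, with $P$ a point. Let $g''_{x,s}$ be the end result. It has three properties.
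\begin{itemize}[leftmargin=*]
\item All $g''_{x,s}$ equal $\delta^2G_\tau+\gamma$ on a smaller tube $T''\subset T'$.
\item The family $g''_{x,1}$ is frozen on $C'$.
\item We have $g''_{x,0}=g_x'$ outside $T'$. By \eqref{E:GL}, $g''_{x,0}=F+\gamma$ on $T'$, where $F$ is a PSC metric on $D^3$, independent of $x$, which is a radial multiple of $|dz|^2$.
\end{itemize}
Replace $T''$ by $S^2\times D^{n-2}$ with the metric $\delta^2g_{S^2}+\delta_0^2G$. Identify the result with $V$ by the identity outside $T$ and by a radial diffeomorphism of $D^{n-2}$ on $T$. We obtain a deformation on $V$ whose end is frozen on $C$.

It remains to join its initial family to $g_x$. On $\overline{T'\setminus T''}=S^2\times I\times S^{n-3}$ the initial metric is $v(t)^4(g_{S^2}+dt^2)+\gamma$. Here $v$ is constant near each end of $I$, equals $1$ at the outer end, and satisfies $-8v''+2v>0$. Deform $v$ linearly to $1$, and change the radius of $S^2$ in the inner piece to match. These metrics have PSC. The last one is $g_x$ with a lengthened neck, up to a radial diffeomorphism of $D^{n-2}$, which is isotopic to the identity relative to the boundary.
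\end{proof}

\subsection{Exhaustions under the \texorpdfstring{$\pi$--$\pi$}{pi-pi} condition}

\begin{lemma}\label{L:topology}
Let $M$ satisfy condition \textup{(b)} of Theorem~\ref{T:high}. Let $V$ be $M$ or the exterior of a domain in $M$. Suppose that $V$ is connected and that $\pi_1(V)\to\pi_1(M)$ is an isomorphism. Then every compact $K\subset V$ lies in a domain $C$ as in Lemma~\ref{L:surgery}, such that $V_C$ is connected and $\pi_1(V_C)\to\pi_1(M)$ is an isomorphism.
\end{lemma}

\begin{proof}
Call a non-empty domain $C$ \emph{good} if $V_C$ is connected, $\pi_1(V_C)\to\pi_1(V)$ is an isomorphism, and $w_2$ is non-zero on $\pi_2(V_C)$ whenever it is non-zero on $\pi_2(V)$. By (b), $K$ lies in a good domain $C$. Attaching handles of index at most $2$ inside $V$ preserves goodness. Indeed, the old exterior is obtained from the new one by attaching handles of index at least $n-2\ge3$. After attaching $1$-handles, we may assume that $C$ and $\p_+C$ are connected.

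We next arrange that $\pi_1(\p_+C)\to\pi_1(C)$ is onto. Each of finitely many generators of $\pi_1(C)$ is homotopic in $V$ to a loop in $V_C$. Choose a connected domain $D$ in $V_C$ such that $D$ contains these loops and $C\cup D$ contains the homotopies. By van Kampen's theorem, $\pi_1(D)\to\pi_1(C\cup D)$ is onto. Take a handle decomposition of $D$ relative to $\p_+C$, ordered by index, and let $D_2$ consist of the collar and the handles of index at most $2$. Then $\pi_1(D_2)\to\pi_1(C\cup D_2)$ is still onto. Moreover, $D_2$ is obtained from $\p_+D_2$ by attaching handles of index at least $3$. So $\p_+D_2$ is connected and $\pi_1(\p_+D_2)\cong\pi_1(D_2)$. We replace $C$ by $C\cup D_2$.

Now the pair $(C,\p_+C)$ is $1$-connected and $n\ge5$. By Wall's theorem \cite[Theorem~3]{Wall}, $C$ has a handle decomposition relative to $\p_+C$ without handles of index $0$ or $1$. Dually, $C$ is obtained from a thin domain $C_0$ by attaching handles $D^2\times D^{n-2}$ along $D^2\times S^{n-3}$.

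The belt circles $\p D^2\times\{0\}\subset\p_+C$ are null-homotopic in $V$, and hence in $V_C$. Since $n\ge5$, they bound disjoint embedded discs in $V_C$. Together with the cocores $D^2\times\{0\}$, these discs form embedded $2$-spheres. By goodness, we can alter the discs by elements of $\pi_2(V_C)$ so that $w_2$ vanishes on each sphere. Their normal bundles are then trivial, and we choose framings which extend those of the cocores.

Attach neighbourhoods of the discs to $C$ as $2$-handles. The new domain is good. It is the union of $C_0$ with disjoint copies of $S^2\times D^{n-2}$, each attached along the product of a hemisphere with $S^{n-3}$. Surgery on the core spheres turns each copy into $D^3\times S^{n-3}$, attached along the same half of its boundary. Attaching such a piece does not change the diffeomorphism type. Hence the surgered domain is diffeomorphic to $C_0$ relative to $\p V$, so it is thin.
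\end{proof}

\subsection{Proof of Theorem~\ref{T:high}}

In case (a), let $\cV$ consist of the manifolds $M_{W_j}$. In case (b), let it consist of the manifolds $V$ in Lemma~\ref{L:topology}. We allow all PSC boundary metrics. By Lemmas~\ref{L:handle}, \ref{L:surgery} and~\ref{L:topology}, condition (F) holds for all families. So the three spaces are empty or weakly contractible, by Proposition~\ref{P:criterion}.

Every PSC metric on $\p V$ extends over a thin domain to a PSC metric which is a product near the boundary \cite{Gajer,Carr}. The same holds for the domains of Lemma~\ref{L:surgery}, since they arise from thin domains by interior surgeries of codimension three \cite{GL}. Use this to extend a metric over an exhaustion of $M$, rescaling and inserting long cylinders as in the proof of Proposition~\ref{P:criterion}. The result lies in $\Ro(M)$. \qed

\section{Index theory and non-contractibility}\label{S:index}

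In this section we prove Theorem~\ref{T:index} and Corollary~\ref{C:iff}. We use complex spinors and complex K-theory, with degrees taken mod $2$.

\subsection{The index of a \texorpdfstring{$C^\infty_{\loc}$}{locally smooth}-continuous family}

\begin{lemma}\label{L:index}
Let $M$ be a spin $n$-manifold and $(X,X_0)$ a compact polyhedral pair. Let $D_x$ be the Dirac operators of a $C^\infty_{\loc}$-continuous family of complete metrics, twisted by a $C^\infty_{\loc}$-continuous family of unitary connections on a fixed bundle. Suppose that the curvature term in the Lichnerowicz formula is at least $\frac14$ outside one compact set for all $x$, and everywhere for $x\in X_0$. Then the family has an index in $K^n(X,X_0)$, which is natural in $(X,X_0)$ and hence homotopy invariant.
\end{lemma}

\begin{proof}
Identify the spaces of $L^2$-spinors by the pointwise isometries of \cite{BoGa}. The compactly supported smooth spinors form a common core, on which $D_x$ depends continuously on $x$. So $F_x=D_x(1+D_x^2)^{-1/2}$ and $(1+D_x^2)^{-1/2}$ are strongly continuous.

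Choose a compactly supported function $\beta$ with $D_x^2+\beta^2\ge\frac14$ for all $x$, and put $T_x=\beta(1+D_x^2)^{-1/2}$. By Rellich's theorem, the operators $T_x$ map the unit ball into one compact set. As $T_x^*$ is strongly continuous, $T_x$ is therefore norm continuous. From $D_x^2+\beta^2\ge\frac15(1+D_x^2)$ we get $F_x^2+T_x^*T_x\ge\frac15$.

Thus $F$ is a self-adjoint operator on a Hilbert $C(X)$-module, invertible modulo compact operators and invertible over $X_0$. It is odd for the spinor grading if $n$ is even. Such an operator defines the asserted class.
\end{proof}

We also use the relative index theorem \cite{Bunke}, \cite[\S3.4]{BERW}. For families which are constant outside a compact set, it says that the total index is unchanged by cutting and regluing along a closed neck on which the family is constant.

\subsection{Proof of Theorem~\ref{T:index}(i)}

Rescaling gives a path in $\Ro(M)$, so we may assume that $\kappa_g\ge2$. Choose a smooth function $\chi:M\to[0,1]$ which takes only the values $0$ and $1$ outside a compact set, and takes each of them on an unbounded set. For a map $f:(X,X_0)\to(\Ro(M),g)$, the metrics
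\[
\chi f(x)+(1-\chi)g
\]
are complete and have $\kappa\ge1$ outside a fixed compact set. Let $I(f)\in K^n(X,X_0)$ be their index. This defines a homomorphism $I:\pi_k(\Ro(M),g)\to\tilde K^n(S^k)\cong\ZZ$. We show that it is non-zero by moving a family of small discs from one end of $M$ to another.

By \cite[Theorem~A]{BERW}, since $n\ge6$ and $n+k\equiv0$ mod $4$, there is a family $\gamma_y$, $y\in S^{k-1}$, of PSC metrics on $\{|z|\le2\}\subset\RR^n$ with the following properties. All $\gamma_y$ equal $G$ near the boundary, $\gamma_{y_0}=G$, and the index difference of the family has infinite order. The index difference is the index of the metrics $(1-s)G+s\gamma_y$, capped off to metrics on $S^n$, over $S^{k-1}\times([0,1],\{0,1\})$. Complexification is injective on $KO_{n+k}=\ZZ$, so the order is also infinite in complex K-theory.

Let $p:\RR\to M$ be a proper smooth path with $\chi(p(t))=0$ for $t\ll0$ and $\chi(p(t))=1$ for $t\gg0$. Choose an orthonormal frame along it. Apply Lemma~\ref{L:GL} to $g$ in normal coordinates at $p(t)$, with $P$ a point. The conditions on the parameters are locally uniform in $t$. We may therefore choose $\Lambda$, $\rho\le1$, $\delta$ and $\tau$ as continuous functions of $t$. Then replace $\delta^2G_\tau$ on $\{r\le2\tau\}$ by the corresponding copy of $\delta^2\gamma_y$. If $\delta$ is small, we obtain metrics $g_{y,t}\in\Ro(M)$ which equal $g$ outside the unit ball about $p(t)$. They tend to $g$ in $C^\infty_{\loc}$ as $t\to\pm\infty$. So they define a map
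\[
\Pi:S^{k-1}\times\big([-\infty,\infty],\{\pm\infty\}\big)\to(\Ro(M),g).
\]

For large $T$, the metric $\chi g_{y,t}+(1-\chi)g$ equals $g$ if $t\le-T$ and equals $g_{y,t}$ if $t\ge T$. In both cases it has $\kappa\ge1$. Hence $I(\Pi)$ is the index of a family of paths from $g$ to $g_{y,T}$, all equal to $g$ outside one compact set. By convexity of the space of metrics, any such family of paths has the same index.

We take the PSC path of Lemma~\ref{L:GL} from $g$ to $g_{y_0,T}$, followed by the straight segment to $g_{y,T}$. The first part contributes nothing. By the relative index theorem, the second part contributes the index difference of $\gamma_y$. So $I(\Pi)$ has infinite order, and it vanishes on $\{y_0\}\times[-\infty,\infty]$. After collapsing the ends, the source of $\Pi$ is homotopy equivalent to $S^k\vee S^1$, where $S^1$ corresponds to $y_0$. Thus $I$ is non-zero on the summand $S^k$. \qed

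\begin{remark}
The paths $t\mapsto g_{y,t}$ show that a PSC sphere attached by connected sum can be removed by a $C^\infty_{\loc}$-continuous path, all of whose members equal $g$ at infinity. So the metrics obtained from Carr's spheres in \cite[\S5.2]{Shi} lie in a single path component for this topology. The argument given there distinguishes them for paths with a fixed compact support.
\end{remark}

\subsection{Proof of Theorem~\ref{T:index}(ii)}

Botvinnik and Gilkey \cite{BG} construct PSC metrics $h_1,h_2,\dots$ on $N$ and two flat unitary bundles $F_0,F_1$ of equal rank, such that the differences of twisted eta invariants
\[
\rho(h_i)=\eta(D_{h_i,F_1})-\eta(D_{h_i,F_0})
\]
are pairwise distinct. The class $[F_1]-[F_0]$ is torsion. After passing to multiples and adding trivial bundles, we may therefore regard $F_0,F_1$ as two flat connections $\nabla_0,\nabla_1$ on one bundle. We may assume that they agree on the ball used for the connected sum. They then induce two flat connections on $M$ which agree outside a compact set.

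For $g\in\Ro(M)$, let $\spf(g)\in K^1([0,1],\{0,1\})=\ZZ$ be the index given by Lemma~\ref{L:index} for the linear path of connections. This is the spectral flow studied in \cite[\S3]{Shi}. By the same lemma, it is constant on the path components of $\Ro(M)$.

Fix $h'\in\Ro(N')$. Form the Gromov--Lawson connected sums $h_i\#h'$, rescaled to lie in $\Ro(M)$. By the relative index theorem, $\spf(h_i\#h')$ equals the corresponding spectral flow on $(N,h_i)$. Up to an overall sign, the Atiyah--Patodi--Singer formula \cite{APS} expresses the latter as
\[
\int_N\hat A(N,h_i)\operatorname{Tch}(\nabla_0,\nabla_1)+\tfrac12\rho(h_i),
\]
where $\operatorname{Tch}$ is the Chern--Simons form. This form is closed because both connections are flat, so the integral does not depend on $i$. Hence the integers $\spf(h_i\#h')$ are pairwise distinct. \qed

\subsection{Proof of Corollary~\ref{C:iff}}

If $M$ has one end, add the bounded complementary components to the members of the exhaustion. Then condition (b) of Theorem~\ref{T:high} holds, so $\Ro(M)$ is weakly contractible. If $M$ has at least two ends, then by Theorem~\ref{T:index}(i) the space $\Ro(M)$ is empty or has a non-trivial homotopy group. If $M$ is closed, then $\Ro(M)\simeq\Rp(M)$ by rescaling, and the same alternative holds by \cite[Theorem~A]{BERW}. \qed

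\end{document}
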